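# Reflection groups, totally geodesic surfaces, and orbit closures in principal strata

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Teichmüller totally geodesic subvarieties of $\mathcal M_{g,n}$ of dimension at least two. Up to covering constructions they are entire moduli spaces and exactly four surfaces. One of the four is new: it lies in $\mathcal M_{3,4}$ and comes from the Weyl group $F_4$. We also classify, in every genus, the orbit closures of rank at least two in the principal strata of abelian and of quadratic differentials. The abelian list contains a new seven-dimensional orbit closure in genus five.

## 1. Introduction

An *invariant subvariety* is a $\mathrm{GL}_2^+(\mathbb R)$-orbit closure in a stratum of differentials. Let $V$ be the image of its tangent space in absolute cohomology. Its *rank* is $\frac12\dim V$. Mirzakhani conjectured that invariant subvarieties of rank at least two are strata or loci of covers of strata.

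**Previous work.** Aulicino and Nguyen [AN1, AN2] completed the proof of the conjecture in genus three. Higher rank classifications are also known in genus two [Mc], in hyperelliptic components [Ap1], in rank at least $g/2+1$ [AW], and in $\mathcal H(6)$ [SY]. Yang [Ya] proved general inequalities between rank and dimension. The conjecture is false in general: [MMW, EMMW] construct finitely many rank two counterexamples from dihedral covers of $\mathbb P^1$.

An irreducible subvariety $N\subset\mathcal M_{g,n}$ is *totally geodesic* if it contains every Teichmüller geodesic tangent to it at a general point. Three of the counterexamples give primitive totally geodesic surfaces. Wright [Wr] proved that every complex totally geodesic submanifold of Teichmüller space of dimension at least two covers a totally geodesic subvariety, and that each $\mathcal M_{g,n}$ contains finitely many of these. Their classification is posed as an open problem in [Be, AHW], with partial results in [Be, BS]. Jia [Ji] recently treated dimension at least three. All the exceptional examples, however, have dimension two.

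**Results.** Marked points are unordered. A cover $(X,P)\to(X_0,P_0)$ is *admissible* if it is branched only over $P_0$, the set $P$ lies over $P_0$, and $P$ contains every unramified point over $P_0$. A *covering construction* takes a subvariety to a component of the locus of admissible covers of its members, of a fixed topological type. A totally geodesic subvariety is *primitive* if it does not arise in this way from covers of degree greater than one.

**Theorem A.** *Every totally geodesic subvariety of $\mathcal M_{g,n}$ of dimension at least two is obtained by a covering construction from an entire moduli space or from one of the following four primitive totally geodesic surfaces.*

| Group | Ambient space | Generic stratum | Source |
|---|---|---|---|
| $I_2(6)$ | $\mathcal M_{1,3}$ | $\mathcal Q(1^3,-1^3)$ | [MMW] |
| $I_2(8)$ | $\mathcal M_{1,4}$ | $\mathcal Q(1^4,-1^4)$ | [EMMW] |
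| $I_2(10)$ | $\mathcal M_{2,1}$ | $\mathcal Q(1^5,-1)$ | [EMMW] |
| $F_4$ | $\mathcal M_{3,4}$ | $\mathcal Q(1^{12},-1^4)$ | new |

Write $QN$ for the set of quadratic differentials generating geodesics in $N$.

**Corollary.** *Every invariant subvariety of a principal stratum $\mathcal Q(1^{4g-4+n},-1^n)$ is either a closed orbit or is open and dense in $QN$ for some $N$ in Theorem A.*

An invariant subvariety of abelian differentials is *primitive* if its generic member is not a translation cover of degree greater than one. Every invariant subvariety of rank at least two in a principal stratum consists of covers of the members of a primitive one. The primitive one has the same rank and again lies in a principal stratum.

For $g=4$, respectively $g=5$, consider pairs $(X,\omega)$ in which $X$ is the holonomy double cover of a differential in $\mathcal Q(4,1,-1)$, respectively $\mathcal Q(4,4)$, and $\omega$ is *any* anti-invariant holomorphic form with simple zeros. Let $\mathcal L_g\subset\mathcal H(1^{2g-2})$ be the closure of this set.

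**Theorem B.** *A primitive invariant subvariety of $\mathcal H(1^{2g-2})$ of rank at least two is one of the following:*

1. *the whole stratum;*
2. *the locus of holonomy double covers of a component of a stratum $\mathcal Q(2^a,-1^b)$;*
3. *$\mathcal L_4$ or $\mathcal L_5$.*

*The loci $\mathcal L_4$ and $\mathcal L_5$ are primitive rank two invariant subvarieties, of dimensions 6 and 7, and are not of type 1 or 2.*

The new results are the dimension two case of Theorem A, the classification in Theorem B, and the two examples $F_4$ and $\mathcal L_5$. Both examples are defined over $\mathbb Q$ in period coordinates, so they are counterexamples to the conjecture as stated in [AN1]. I claim no novelty for dimension at least three in Theorem A, although the proof here does not use [Ji]. Nor do I claim it for $\mathcal L_4$, which is of dihedral type; compare the pentagon construction in [EMMW, Appendix B].

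**Method.** The differentials of the family on a fixed curve $X$ define a map $X\to Y$. The values of $\omega$ on the sheets of this map span a local system. If that system has rank one, the family is standard. Otherwise its monodromy is a reflection group, and a count of zeros determines the group. The examples are proved invariant by a dimension count, as in [MMW, EMMW, Ap2].

## 2. Set-up

We use the following known facts.

**(F1)** Invariant subvarieties are the irreducible closed subvarieties of strata that are locally defined by real linear equations in period coordinates [EMM, Fi2]. By analytic continuation it is enough to check linearity on an open subset.

**(F2)** The space $V$ is a Hodge substructure [Fi1]. The relative class of each form in $V^{1,0}$ is tangent to the invariant subvariety ([Fi2, Theorem 4.2]; see [Ya, Lemma 2.1]).

**(F3)** If $N$ is totally geodesic of dimension $k$, then $QN$ is algebraic and invariant, and its fiber over a smooth point is a $k$-dimensional vector space. Conversely, suppose an invariant subvariety $\mathcal M$ of quadratic differentials has image with closure $N$, and $\dim\mathcal M=2\dim N$. Then $N$ is totally geodesic and $\mathcal M$ is open and dense in $QN$. See [Wr] and [Be, §1 and Proposition 2.1].

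In a principal quadratic stratum the tangent space of $\mathcal M$ equals $V$, and the kernel of the projection to moduli space is $V^{1,0}$. So the converse in (F3) always applies there, and the Corollary follows from Theorem A.

We treat two cases together. Let $Q(X)$ be the space of quadratic differentials with at most simple poles at the marked points and no other poles.

- **Case (Q).** $N$ is totally geodesic of dimension $k\ge2$. Let $S\subset Q(X)$ be the fiber of $QN$, and put $\kappa=\frac12$.
- **Case (A).** $\mathcal M\subset\mathcal H(1^{2g-2})$ has rank $k\geq2$, and $N$ is the closure of its image in $\mathcal M_g$. Let $S=V^{1,0}$, and put $\kappa=1$. Since $V$ is locally constant, (F2) shows that the fibers of $\mathcal M\to N$ are locally open subsets of $S$.

Pass to a finite cover of a Zariski open subset of $N$, with level structure. Then the spaces $S$ form a vector bundle, and the Teichmüller direction of each nonzero member of $S$ is tangent to $N$. Call $\varphi\in Q(X)$ *conormal* if it annihilates $T_XN$.

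Ratios of members of $S$ generate the function field of a curve $Y$, giving a map $\pi:X\to Y$. Let $\Delta\subset Y$ consist of the branch values and the images of the marked points and of the base points of $S$. After shrinking the base, these data form a topologically locally trivial family. Apart from base points, a general member of $S$ has simple zeros exactly over $m\ge1$ distinct points $\lambda_1,\dots,\lambda_m\notin\Delta$. Dividing $S$ by this member gives a $k$-dimensional space $\Lambda\ni1$ of functions on $Y$, with at most simple poles at the $\lambda_j$ and no other poles. Put $\Delta'=\Delta\cup\{\lambda_j\}$.

In case (A), call the chosen member $\omega$ and put $\hat X=X$ and $q=\omega^2$. In case (Q), call it $q$, and let $(\hat X,\omega)$ be its holonomy double cover. This cover is connected, and if $\beta$ is an anti-invariant holomorphic form on it, then $\beta\omega\in Q(X)$.

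A tangent vector to the stratum is represented by a closed one-form $v$ on $\hat X$ that vanishes near the singularities. Its Beltrami differential is $v^{0,1}/\omega$. Up to a constant, its pairing with an integrable quadratic differential $\beta\omega$ is therefore

$$\int_{\hat X}\beta\wedge v. \tag{1}$$

Let $E$ be the permutation local system of $\hat X\to Y$ on $Y\setminus\Delta'$. The sheets give it a real structure and a bilinear form $\langle a,b\rangle=\sum a_ib_i$. We regard meromorphic functions and forms on $\hat X$ as $E$-valued functions and forms on $Y$. "Holomorphic" for such an object means holomorphic on $\hat X$: bounded for functions, square integrable for forms. Note that $\langle\alpha,\beta\rangle$ is the trace of $\alpha\beta$.

Write $\omega=h\,dy$ locally, with $h=(h_i)$. **Let $U\subset E$ be the span of the values of $h$.** By the identity theorem, $U$ is a sub-local system. Let $r$ be its rank and $\Pi:E\to U$ the Hermitian orthogonal projection. This projection is flat, so it preserves meromorphic and holomorphic functions and forms. In case (Q), everything with values in $U$ is anti-invariant.

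## 3. The local system $U$

**Lemma 1.** *The general points at which $U=\overline U$ are dense in the family.*

*Proof.* Flat endomorphisms of $E$ act on $H^1(Y\setminus\Delta',E)\supset H^1(\hat X)$, preserving holomorphic and antiholomorphic forms. The system $U$ is the common kernel of the endomorphisms that kill $\omega$.

Move slightly along the $\mathrm{GL}_2^+(\mathbb R)$-orbit to a form $\omega'$ with $[\omega']=[\omega]+\varepsilon[\bar\omega]$, where $\varepsilon\neq0$. The two covers are topologically identified. By the Hodge decomposition, an endomorphism kills $[\omega']$ exactly when it kills both $\omega$ and $\bar\omega$. So the local system of $\omega'$ is $U+\overline U$. ∎

From now on we work at such a point. Then $\ker\Pi$ is also the orthogonal complement of $U$ for $\langle\ ,\ \rangle$.

The next proof is in the spirit of Rudin's equimeasurability theorem, as used in [Ma].

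**Lemma 2.** *If $\varphi$ is conormal, then $\Pi(\varphi/\omega)=0$.*

*Proof.* Let $\mu$ be the pushforward to $Y$ of the finite complex measure $\varphi\bar q/|q|$. Put $K(z)=(\bar z/|z|)^{2\kappa}$. Pairing $\varphi$ with the Teichmüller directions of the members of $S$ gives

$$\int_YK(f-c)\,d\mu=0$$

for all nonconstant $f\in\Lambda$ and all $c\in\mathbb C$.

Away from the origin, the Fourier transform of $K$ is smooth, homogeneous and equivariant under rotations. It vanishes nowhere there, since otherwise it would be supported at the origin and $K$ would be a polynomial. So every Schwartz function whose Fourier transform has compact support away from $0$ is the convolution of $K$ with a Schwartz function. All such functions integrate to zero against $f_*\mu$, and hence $f_*\mu=0$.

It follows that $\int e^{i\operatorname{Re}f}d\mu=0$ for all $f\in\Lambda$. So the pushforward of $\mu$ under the evaluation map $Y\setminus\Delta'\to\Lambda^*$ vanishes. This map is injective off a finite set, so $\mu=0$.

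Writing $\varphi/\omega=(\psi_i)\,dy$, this says that $\sum_i\psi_i(y)\overline{h_i(y)}=0$. By polarization, $\sum_i\psi_i(y)\overline{h_i(y')}=0$ for all nearby $y,y'$. This is the claim. ∎

**Lemma 3.** *The holomorphic $U$-valued forms are exactly $\Lambda\omega$, and $U$ is irreducible. In case (Q), $\Pi(Q(X)/\omega)=\Lambda\omega$.*

*Proof.* The forms in $\Lambda\omega$ are holomorphic and $U$-valued.

In case (Q), no nonzero member of $S$ is conormal, because it pairs nontrivially with its own Teichmüller direction. By dimension, $Q(X)$ is the direct sum of $S$ and the conormal space. Lemma 2 gives $\Pi(Q(X)/\omega)=\Lambda\omega$. The space $Q(X)/\omega$ contains all holomorphic $U$-valued forms.

In case (A), $H^{1,0}=S\oplus(V^\perp)^{1,0}$. For $\beta$ in the second summand, $\beta\omega$ is conormal by (1), so $\Pi\beta=0$.

Finally, suppose $U=U_1\oplus U_2$ nontrivially. Both components of $\omega$ are nonzero and holomorphic, and neither is a multiple of $\omega$ by a function. This contradicts the first assertion. ∎

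Let $x\in X$, let $e_x$ be the ramification index of $\pi$ at $x$, and let $t$ be a coordinate centered at $\pi(x)$. On the sheets through $x$, expand $\omega$ in terms $t^\theta dt/t$. The least exponent that occurs is

$$\theta_x=\frac{\operatorname{ord}_xq+2}{2e_x}>0 .$$

**Lemma 4.** *In case (Q):*

(a) *If $\theta_x\ge1$, then $x$ is unramified and unmarked, and $\theta_x<2$.*

(b) *If an integer exponent occurs at $x$, then $x$ is unmarked and $e_x\theta_x\le1$.*

*Proof.* Let $\theta$ occur at $x$, with fractional part $\{\theta\}$. Let $u\in U$ be the coefficient of $t^\theta dt/t$ in $\omega$. Let $u'\ne0$ be the part of $u$ supported on the sheets through $x$.

Then $\psi=t^{-\{\theta\}}\overline{u'}\,dt/t$ is a germ of an anti-invariant meromorphic form on $\hat X$, supported near the points over $x$. Its residues sum to zero by anti-invariance. So some anti-invariant meromorphic form $\beta$ has the same principal part as $\psi$ and no other poles.

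Since $\langle\overline{u'},u\rangle\ne0$, we have $\Pi\overline{u'}\ne0$. Hence $\Pi\beta$ is not holomorphic, and Lemma 3 gives $\beta\omega\notin Q(X)$. The order of $\psi\omega$ at $x$ is $e_x(\theta_x-\{\theta\})-2$. Therefore

$$e_x(\theta_x-\{\theta\})\le1,$$

and the left side is at most $0$ if $x$ is marked. Take $\theta=\theta_x$ for (a), and $\theta\in\mathbb Z$ for (b). ∎

## 4. The monodromy is a reflection group

In Sections 4 and 5 assume $r\ge2$. Let $W$ be the monodromy group of $U$. It is a finite real orthogonal group. Let $c_y$ be the codimension of the fixed space of the local monodromy at $y$. Since $U$ is real and has no invariant vectors, the Chevalley–Weil formula counts its holomorphic forms:

$$k=r(g_Y-1)+\tfrac12\sum_yc_y. \tag{2}$$

At each $\lambda_j$ the monodromy is $1$ in case (A) and $-1$ in case (Q).

**Lemma 5.** $Y=\mathbb P^1$.

*Proof.* Put $\theta(y)=\min_{\pi(x)=y}\theta_x$. By Riemann–Hurwitz,

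$$\sum_xe_x(\theta_x-1)=(\deg\pi)(2g_Y-2).$$

If $\theta_x$ were constant on every fiber, the algebraic functions $h_i/h_j$ would be bounded, hence constant, and $r$ would be $1$. Thus $\sum_y(\theta(y)-1)<2g_Y-2$.

Always $\theta(y)-1\geq-c_y/2$. Indeed $\theta(y)$ is positive, it lies in $\mathbb Z$ if $c_y=0$, and it lies in $\frac12\mathbb Z$ if $c_y=1$. At $y=\lambda_j$ we have the better bound $\theta(y)-1=\kappa\ge1-c_y/2$. Summing and using (2) gives

$$m<k-(r-2)(g_Y-1).$$

If $g_Y\ge1$, then $m<k$. But on such a curve a divisor of degree $m\geq1$ has at most $m$ independent sections, whereas $\dim\Lambda=k$. ∎

Choose a coordinate $y$ with $\lambda_1=\infty$. Near $\infty$,

$$h=y^{-2-\kappa}\bigl(u+O(1/y)\bigr),\qquad u_i\neq0\text{ for all }i. \tag{3}$$

Let $\Xi$ be the space of $U$-valued meromorphic functions on $\hat X$ with at most simple poles over $\infty$ and no other poles. Near $\infty$ such a function has the form $y^\kappa(v+O(1/y))$ with $v\in U$.

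**Lemma 6.** *We have $\dim\Xi\ge r-1$, and $\langle\xi,h\rangle=0$ for all $\xi\in\Xi$. If $0\ne\xi\in\Xi$ and $y_0\in\mathbb C$, then*

$$\alpha=d\xi-\kappa\,\xi\,\frac{dy}{y-y_0}$$

*is not of the form $\Pi(\varphi/\omega)$ with $\varphi\in Q(X)$.*

*Proof.* A principal part $y^\kappa v$, with $v\in U$, is realized by a meromorphic function exactly when its residue pairing with every holomorphic form vanishes. Only the $U$-component of the form matters. That component is $f\omega$ with $f=O(y)$, by Lemma 3. So by (3) it suffices that $\langle v,u\rangle=0$. Applying $\Pi$ to the resulting functions gives $\dim\Xi\geq r-1$.

The form $\xi\omega$ is holomorphic on $\hat X$. Its trace $\langle\xi,\omega\rangle$ is a holomorphic form on $\mathbb P^1$, so it vanishes.

Suppose $\alpha=\Pi(\varphi/\omega)$. Then

$$\langle\varphi/\omega,\omega\rangle=\langle\alpha,\omega\rangle=\langle d\xi,\omega\rangle .$$

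So the quadratic differential $\varphi-\omega\,d\xi$ on $X$ has trace zero on $Y$. Its poles are at most simple and lie over $\Delta'$.

Every tangent vector to our family deforms $(X,\pi^{-1}\Delta')$ by a Beltrami differential pulled back from $Y$. It therefore pairs to zero with $\varphi-\omega\,d\xi$. It also pairs to zero with $\omega\,d\xi$, by (1) and Stokes' theorem. Thus $\varphi$ is conormal, and $\alpha=0$ by Lemma 2.

It follows that $\xi=(y-y_0)^\kappa v$ with $v$ flat. Then $v$ spans a rank one sub-local system of $U$, contradicting irreducibility. ∎

The vectors $\ell_i\in U$ obtained by applying $\Pi$ to the basis of sheets are real and nonzero. They form one orbit $W\ell$, and $h_i=\langle\ell_i,h\rangle$.

**Proposition 7.** *We have $m=1$ and $k=2$. There are exactly $\nu$ points $y_j\in\mathbb C$ at which $U$ has nontrivial monodromy, where*

$$\nu=r+4\ \text{ in case (Q)},\qquad \nu=2r+4\ \text{ in case (A)}.$$

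*The monodromy at $y_j$ is the reflection in a vector $\rho_j$. With $t=y-y_j$,*

$$h=t^{-1/2}a(t)\rho_j+b(t), \tag{4}$$

*where $a,b$ are holomorphic in $t$, $a(0)\ne0$, and $b\perp\rho_j$.*

*Finally, if $\ell_i$ is fixed by the local monodromy at a point $y_0\in\mathbb C$, then $h_i(y_0)\neq0$.*

*Proof.* The leading terms of $\alpha$ cancel at $\infty$, so $\alpha\omega$ is always holomorphic over $\infty$. By Lemma 6, $\alpha\omega$ must therefore fail to satisfy the conditions defining $Q(X)$ at some point over $y_0$.

Suppose $m\ge2$, and take $y_0=\lambda_2$. In case (Q), $\xi$ vanishes over $y_0$ by anti-invariance, so $\alpha$ is holomorphic there. In case (A), $\alpha$ has at most simple poles there, at zeros of $\omega$. Either way $\alpha\omega\in Q(X)$, a contradiction. So $m=1$ and $k=2$.

Now let $y_0\in\mathbb C$ be arbitrary. The limit $\xi(y_0)$ lies in the fixed space of the local monodromy. If $\xi(y_0)=0$, then $\alpha$ is holomorphic over $y_0$, so $\xi=0$. Thus evaluation at $y_0$ is injective on $\Xi$, and $c_{y_0}\le1$. Formula (2) now gives $\nu$.

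We also have $\theta(y_0)\le1$. Otherwise $\omega/(y-y_0)$ would be holomorphic, contradicting Lemma 3.

If $c_{y_0}=0$, then $h(y_0)\ne0$, and evaluation maps $\Xi$ onto $h(y_0)^\perp$. If $c_{y_0}=1$, evaluation maps $\Xi$ onto the mirror, and $h$ has the form (4). If $a(0)$ were zero, then $b(0)$ would be a nonzero vector of the mirror orthogonal to all values $\xi(y_0)$. This is impossible because the mirror is real.

It remains to prove the last assertion. In case (Q) it follows from Lemma 4(a), because the relevant $\theta_x$ is an integer.

In case (A), suppose $h_i(y_0)=0$. The corresponding point $x$ is a zero of $\omega$, and it is unramified because the zeros are simple. By the description of the image of evaluation, some $\xi$ has $\xi(y_0)=\ell_i$. Choose a form $\beta_1$ whose only poles are a simple pole of residue $-1$ at $x$ and a simple pole at one point over $\infty$. Put $\beta=\beta_1+\alpha-\Pi\beta_1$. Its poles are simple and lie at $x$ or over $\infty$. So $\beta\omega\in Q(X)$ and $\Pi\beta=\alpha$, contradicting Lemma 6. ∎

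## 5. Determining the group

By Proposition 7, $W$ is an irreducible finite real reflection group. For real $v\ne0$ put

$$\Phi(v)=\sum_{j=1}^\nu\frac{\#\{w\in W:\langle wv,\rho_j\rangle\ne0\}}{|W|}.$$

The product $\prod_{w\in W}\langle wv,h\rangle^2$ is a nonzero rational function of $y$. By (3) it vanishes at $\infty$ to order at least $|W|(4+2\kappa)$. By (4) it has at most $|W|\Phi(v)$ poles. For $v=\ell$ both counts are exact, and there are no other zeros by Proposition 7. Hence

$$\Phi(v)\ge4+2\kappa\ \text{ for all }v,\qquad\Phi(\ell)=4+2\kappa. \tag{5}$$

So the minimum of $\Phi$ is $5$ in case (Q) and $6$ in case (A).

Every conjugacy class of reflections occurs among the $\nu$ generators. Therefore $\Phi$ attains its minimum only on the edges of the Weyl chambers. We go through the classification of reflection groups, writing $\epsilon_i$ for the standard basis.

**One class of reflections.** Here $\min\Phi=\nu\delta$, where $1-\delta$ is the largest proportion of mirrors through a line.

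| $A_r$ | $D_r$ | $E_6$ | $E_7$ | $E_8$ | $H_3$ | $H_4$ | $I_2(j)$, $j$ odd |
|---|---|---|---|---|---|---|---|
| $\frac2{r+1}$ | $\frac2r$ | $\frac49$ | $\frac37$ | $\frac{19}{40}$ | $\frac23$ | $\frac34$ | $1-\frac1j$ |

For $r\ge2$, the equation $(r+4)\delta=5$ has no solution, and $(2r+4)\delta=6$ has only the solution $D_4$. There $\ell$ is proportional to $\epsilon_1$, up to $W$ and triality. The remaining edge gives $\Phi=9$.

**$B_r$, $r\ge3$.** If $s\geq 1$ generators are short, then $\Phi(\epsilon_1)=(2\nu-s)/r$. In case (Q) this is less than $5$. In case (A), $s$ is even because the generators have product $1$, and (5) gives $s\le8-2r$. So $r=3$ and $s=2$. The three edges $\epsilon_1$, $\epsilon_1+\epsilon_2$, $\epsilon_1+\epsilon_2+\epsilon_3$ give the values $6,8,6$.

**$F_4$.** With $a$ short and $b$ long generators, the four edges give

$$\tfrac34a+\tfrac12b,\qquad\tfrac12a+\tfrac34b,\qquad\tfrac{11}{12}a+\tfrac34b,\qquad\tfrac34a+\tfrac{11}{12}b .$$

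The first two edges are roots. The minimum is $\nu/2+\min(a,b)/4$. This excludes case (A), and forces $a=b=4$ in case (Q).

**$I_2(2d)$, $d\ge2$.** On a mirror whose class contains $a$ generators, $\Phi=\nu-a/d$. So the larger class contains $d$ generators in case (Q) and $2d$ in case (A).

In every surviving case $-1\in W$. Let $X_0\to Y$ be the cover whose sheets are the elements of $W\ell/\pm1$. Then $\pi$ factors through $X_0$, and $q$ descends to $q_0=\langle\ell,h\rangle^2dy^2$.

By Proposition 7, $q_0$ has a zero of order $2\kappa$ at each point over $\infty$. It has one simple pole for each $\rho_j$ parallel to a vector of $W\ell$, and no other zeros or poles. This gives the complete list.

| Case | $W$ | Generators by class | $\ell$ | Stratum of $q_0$ |
|---|---|---|---|---|
| Q | $I_2(6)$ | $3+3$ | on a mirror | $\mathcal Q(1^3,-1^3)$ |
| Q | $I_2(8)$ | $4+2$ | on a mirror of the first class | $\mathcal Q(1^4,-1^4)$ |
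| Q | $I_2(10)$ | $5+1$ | on a mirror of the first class | $\mathcal Q(1^5,-1)$ |
| Q | $F_4$ | $4+4$ | a root | $\mathcal Q(1^{12},-1^4)$ |
| A | $B_2$ | $4+4$ | a root | $\mathcal Q(2^2,-1^4)$ |
| A | $B_3$ | $8+2$ | $\epsilon_1$ | $\mathcal Q(2^3,-1^2)$ |
| A | $D_4$ | $12$ | $\epsilon_1$ | $\mathcal Q(2^4)$ |
| A | $I_2(6)$ | $6+2$ | on a mirror of the first class | $\mathcal Q(2^3,-1^2)$ |
| A | $B_3$ | $8+2$ | $\epsilon_1+\epsilon_2+\epsilon_3$ | $\mathcal Q(2^4)$ |

## 6. The four surfaces

In case (Q), let $P_0$ be the set of poles of $q_0$. We show that, for each of the four groups, all the resulting pairs $(X_0,P_0)$ lie in one irreducible variety $Z_W$ of dimension at most two. We also prove existence for $F_4$.

Put $D=\prod_j(y-y_j)$ and $\zeta=\sqrt D\,h$. Near $y_j$, with new $a$ and $b$,

$$\zeta=a(t)\rho_j+\sqrt t\,b(t),\qquad a(0)\neq0,\quad b\perp\rho_j. \tag{6}$$

A $W$-invariant polynomial of degree $2j$, evaluated on $\zeta$, is a polynomial in $y$ of degree at most $j(r-1)$. We regard it as a binary form of that degree.

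These forms and $D$ determine $X_0$, which is the Riemann surface of $\langle\ell,\zeta\rangle^2$. They also determine the pencil of differentials $l\,\langle\ell,\zeta\rangle^2dy^2/D$, where $l$ is a linear form, and hence $P_0$. This description is unaffected by Möbius transformations and by rescaling $\zeta$.

### 6.1. The dihedral groups

Let $W=I_2(2d)$ with $d\in\{3,4,5\}$. Choose coordinates in which the invariants are generated by $L=\zeta_1\zeta_2$ and $G_\pm=(\zeta_1^d\pm\zeta_2^d)^2$. Then $G_+-G_-=4L^d$. The zero sets of $G_\pm$ are the two classes of mirrors. We may assume that the lines $(w\ell)^\perp$ belong to $G_+$.

Evaluated on $\zeta$, $L$ is a nonzero linear form and $G_\pm$ have degree $d$. By (6), $G_+$ vanishes at the $d$ points $y_j$ of the first class, and hence nowhere else. The form $G_-$ has odd order at the other $6-d$ points $y_j$ and even order elsewhere. Thus

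$$G_-=D_1R^2,\qquad \deg D_1=6-d,\qquad\deg R=d-3,\qquad D\propto D_1(D_1R^2+4L^d).$$

The pairs $(L,D_1R^2)$ form an irreducible variety of dimension six. On the open set where $D$ has distinct roots, the cover has constant topological type and $\mathrm{GL}_2(\mathbb C)$ acts with finite stabilizers. This gives $Z_W$.

### 6.2. Invariants of $F_4$

The short roots are $\pm\epsilon_i$ and $\frac12(\pm1,\pm1,\pm1,\pm1)$. The long roots are $\pm\epsilon_i\pm\epsilon_j$. An orthogonal map normalizing $W$ exchanges short and long root lines, so we may take $\ell$ short.

Let $\sigma_j$ be the elementary symmetric functions of $\zeta_1^2,\dots,\zeta_4^2$, and put $\tau=\sigma_1^2-4\sigma_2$. Define

$$\alpha_1=-2\tau,\qquad\alpha_{2},\alpha_3=\tau\pm24\zeta_1\zeta_2\zeta_3\zeta_4,\qquad\beta_1=12(\zeta_1^2\zeta_2^2+\zeta_3^2\zeta_4^2)-4\sigma_2,$$

and define $\beta_2,\beta_3$ using the other two pairings of indices. Each triple has sum zero.

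The twelve short root lines split into three orthogonal frames. Up to constants, the differences $\alpha_i-\alpha_j$ are the products of the root forms over these frames. The same holds for the $\beta_i-\beta_j$ and the long roots. The group $W$ permutes each triple.

Put $A_j=\sum\alpha_i^j$, $B_j=\sum\beta_i^j$, $I=\sigma_1$ and $K=6\sigma_1^3-48\sigma_1\sigma_2+288\sigma_3$. Explicitly,

$$A_2=6\tau^2+1152\sigma_4,\qquad A_3=-6\tau(\tau^2-576\sigma_4),\qquad B_2=96\sigma_2^2-288\sigma_1\sigma_3+1152\sigma_4,$$

$$B_3=192\,(27\sigma_3^2+27\sigma_1^2\sigma_4-72\sigma_2\sigma_4-9\sigma_1\sigma_2\sigma_3+2\sigma_2^3).$$

Expanding gives a form of the classical Igusa quartic relation:

$$A_2-B_2=IK,\qquad K^2=12I^6-12I^2(A_2+B_2)-16(A_3-B_3). \tag{7}$$

The invariants $I,K,B_2,B_3$ have degrees $2,6,8,12$ and vanish simultaneously only at $0$. So they generate the invariant ring, and $\mathbb C^4/W$ is the solution set of (7).

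Up to constants, $A_2^3-6A_3^2$ and $B_2^3-6B_3^2$ are the squared products of the positive short and long root forms. On root lines,

$$(K,A_2,A_3,B_2,B_3)=\begin{cases}(6I^3,\,6I^4,\,-6I^6,\,0,\,0)&\text{(short)},\\(-6I^3,\,0,\,0,\,6I^4,\,6I^6)&\text{(long)}.\end{cases} \tag{8}$$

### 6.3. Construction of the $F_4$ surface

In the rest of Section 6 the letter $g$ denotes a quartic. Consider the pencil

$$f_s=y^4+2y^3+s(2y+1).$$

For $f=f_s$ put $H_f=6f'^2-8ff''$ and $T_f=H_f'f-H_ff'$. We regard these as forms of degrees $4$ and $6$. Direct expansion gives

$$H_f=24(y^4-4sy^3-6sy^2-4sy+s^2),\qquad H_f^3-6T_f^2=-55296\,s(s+1)f^3. \tag{9}$$

Take distinct $s_1,s_2\notin\{0,-1\}$. Then $f=f_{s_1}$ and $g=f_{s_2}$ are coprime and have simple roots. Put $w=y(y+1)$ and $c^2=6(s_2-s_1)$, and define

$$\begin{gathered}I=cw,\qquad K=c\,\bigl(6w(fg)'-16w'fg\bigr),\\ A_2=g^2H_f,\quad A_3=g^3T_f,\quad B_2=f^2H_g,\quad B_3=f^3T_g.\end{gathered} \tag{10}$$

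Here $I$ is regarded as a binary cubic, and $I^2=f'g-fg'$.

**These forms satisfy (7).** Put $P=wf'/f$ and $R=wg'/g$. From $w'f'-2f=6w^2$ and $f''=12w$ we get

$$\frac{w^2H_f}{f^2}=6P^2-16w'P+32w,\qquad\frac{w^3T_f}{f^3}=-6P^3+24w'P^2-(16w'^2+48w)P+32ww',$$

and likewise for $g$. With $J=P-R$ and $\Sigma=P+R$, we have $I^2=(fg/w)J$ and $K=I(fg/w)(6\Sigma-16w')$. The first equation of (7) follows. The second reduces to the identity

$$(6\Sigma-16w')^2=12J^2-12(3\Sigma^2+3J^2-16w'\Sigma+64w)+16\bigl(\tfrac92\Sigma^2+\tfrac32J^2-24w'\Sigma+16w'^2+48w\bigr).$$

So (10) defines a multivalued vector $\zeta(y)$ whose branches are permuted by $W$.

**Local behavior.** By (9), the short and long discriminants are nonzero multiples of $f^3g^6$ and $f^6g^3$. Away from the zeros of $fg$, the vector $\zeta$ therefore avoids all mirrors and is unbranched.

At a zero of $f$, (8) shows that a branch of $\zeta$ tends to a nonzero multiple of $\epsilon_1$. The $\beta_i/f$ are the roots of a cubic with holomorphic coefficients and nonzero discriminant. So each $\beta_i-\beta_j$ has order exactly one, and hence so does $\zeta_i^2-\zeta_j^2$ for $2\le i<j\le4$.

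The product $\zeta_2^2\zeta_3^2\zeta_4^2$ has order three. If one factor had order less than one, all three would. So each has order one, and their leading coefficients are distinct. The leading vector of $(\zeta_2,\zeta_3,\zeta_4)$ thus lies on no mirror of the stabilizer of $\epsilon_1$, and the local monodromy negates it. Hence the monodromy is $-1$ on $\epsilon_1^\perp$.

This proves (6), with $b(0)$ not orthogonal to any root in $\epsilon_1^\perp$. At a zero of $g$ the same argument applies with long and short roots exchanged.

**The monodromy is all of $W$.** Let $l$ be a linear form prime to $fg$, and put $h=\zeta\sqrt{l/(fg)}$. The monodromy group $W'$ of $h\,dy$ is generated by eight reflections with product $-1$. Their roots span $\mathbb C^4$, so the values of $h$ do too.

By Chevalley–Weil, this local system has a two-dimensional space of holomorphic forms. It consists of the forms $(l_1/l)h\,dy$ with $l_1$ linear. As in Lemma 3, $W'$ is irreducible. The inequality $\Phi\ge5$ holds for $W'$ by the same count of zeros and poles as before. It excludes $A_4$, $B_4$ and $D_4$, so $W'=W$.

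**The surface.** Let $X\to\mathbb P^1$ be the connected degree 12 cover whose sheets are the short root lines, and put

$$q=\frac{l\,\langle\ell,\zeta\rangle^2}{fg}\,dy^2 .$$

By the local description, $q$ has twelve simple zeros over $l=0$, one simple pole over each zero of $f$, and no other singularities. So $X$ has genus three and $q\in\mathcal Q(1^{12},-1^4)$.

The holonomy cover $\hat X$ has the 24 short roots as its sheets. The class of $\sqrt q$ lies in the summand $V\subset H^1(\hat X)^-$ given by the reflection representation. This summand is rational, locally constant, and four-dimensional.

The family has four parameters $(s_1,s_2,l)$, and its map to the stratum has finite fibers. Indeed, along a connected component of a fiber, $V$ is constant. So the pencil $\sqrt q\,V^{1,0}$ and the map $X\to\mathbb P^1$ are constant up to Möbius transformations, and so are the zero sets of $f$ and $g$. These transformations preserve the critical set $\{0,-1,\infty\}$ of $f/g$. Hence the parameters are constant.

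The family is therefore generically open in $V$. By (F1), its closure is a four-dimensional invariant subvariety defined over $\mathbb Q$. It lies in a principal stratum, so by (F3) it projects to a totally geodesic surface $Z_{F_4}\subset\mathcal M_{3,4}$.

This surface is primitive. Otherwise the whole pencil would be pulled back under a cover of degree greater than one. Then $X\to\mathbb P^1$ would factor through that cover, and two different root lines would give the same function $\langle\ell,h\rangle^2$. This is impossible because the values of $h$ span $\mathbb C^4$.

### 6.4. Uniqueness of the $F_4$ surface

Now let $\zeta$ come from the $F_4$ row of the table. Let $f$ and $g$ be quartics vanishing at the short and long points $y_j$, respectively.

A root is orthogonal to three root lines of its own length, and to two lines in each frame of the other length. By (6),

$$A_2=g^2H,\qquad A_3=g^3T,$$

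with $H,T$ of degrees $4,6$. Also $f^3g^6$ divides the short discriminant, which is nonzero of degree 36. So $H^3-6T^2$ is a nonzero constant multiple of $f^3$.

By (8), $H$ is prime to $f$, and hence to $T$. Differentiating $(H^3-6T^2)/f^3$ gives

$$H^2(H'f-Hf')=2T(2T'f-3Tf').$$

So $T$ is a constant multiple of the nonzero sextic form $H'f-Hf'$.

At a zero of $f$, (8) gives $I^2=-gT/H$, which is that same constant times $gf'$. Hence $I^2dy/(fg)$ has the same residue at all four zeros of $f$. Similarly it has the same residue at all four zeros of $g$. The residues sum to zero, so this form is a nonzero multiple of $d\log(f/g)$.

The ramification divisor of the degree four map $f/g$ is thus twice the divisor of $I$. So the map has three points of ramification index three, with distinct images. Place them at $0,-1,\infty$. The pencil is then spanned by $y^3(y+a)$ and $y+b$, with $2a+4b=6$ and $ab=1$. Coprimality forces $(a,b)=(2,\frac12)$.

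After rescaling, $f=f_{s_1}$, $g=f_{s_2}$ and $I^2=f'g-fg'$. By (8), $H\equiv6f'^2\pmod f$ and $T=H'f-Hf'$. So $H=H_f+\gamma f$ for a constant $\gamma$, and $T=T_f$. By (9), $f^3$ divides $H^3-H_f^3$, which forces $\gamma=0$.

The same argument determines $B_2$ and $B_3$. Replacing $\zeta$ by $i\zeta$ changes the sign of $I$, and (7) determines $K$. So the invariants are those of (10), and $(X_0,P_0)\in Z_{F_4}$.

## 7. Proof of Theorem A

Work at a point given by Lemma 1.

Suppose $r=1$. Since $U$ is real, $h_i=\pm h_j$ for all $i,j$. So $q$ is the pullback of a differential on $Y$, with set of poles $P_0$. By Lemma 4(a), every ramified or marked point lies over $P_0$. Unramified points over $P_0$ are poles of $q$, so they are marked. Thus $\pi$ is admissible. For $\varphi\in Q(Y,P_0)$ the form $\pi^*\varphi/\omega$ is $U$-valued, so Lemma 3 gives $\dim Q(Y,P_0)\le k$.

Suppose $r\ge2$. Then $k=2$, and $(X_0,P_0)$ lies in one of the four varieties $Z_W$. We check that $X\to X_0$ is admissible. Unramified points over $P_0$ are again marked. Let $x$ be a point not over $P_0$.

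- If $\theta_x\ge1$, then $x$ is unramified and unmarked by Lemma 4(a).
- Otherwise $x$ lies over some $y_j$, $\theta_x=\frac12$, and its sheet vector $\ell_i$ is neither parallel nor orthogonal to $\rho_j$. The values of $b$ in (4) span the mirror, so an integer exponent occurs at $x$. By Lemma 4(b), $x$ is unmarked and $e_x\le2$. Since $X_0\to Y$ already ramifies at the image of $x$, the map $X\to X_0$ is unramified at $x$.

The degree of $\pi$ is at most the number of zeros of $q$, so only finitely many topological types of covers occur. A dense subset of $N$ therefore lies in finitely many irreducible varieties of dimension at most $k$. Each is a covering construction over a moduli space or over some $Z_W$. As $N$ is irreducible of dimension $k$, it equals one of them.

Finally, apply this to the three primitive surfaces of [MMW, EMMW]. They lie in $\mathcal M_{1,3}$, $\mathcal M_{1,4}$ and $\mathcal M_{2,1}$, so they are the three dihedral varieties $Z_W$. The fourth surface was constructed in §6.3. ∎

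## 8. Proof of Theorem B

### 8.1. The loci $\mathcal L_4$ and $\mathcal L_5$ are invariant

Let $(X,\eta)$ be the holonomy cover of a differential in $\mathcal Q(4,1,-1)$ or $\mathcal Q(4,4)$, so that $g=4$ or $5$. The anti-invariant holomorphic forms make up a pencil. The divisor of $\eta$ is $2D$, where $D$ is reduced of degree $g-1$.

Some nonzero invariant holomorphic form $\alpha$ vanishes on $D$. For $g=4$ this is one condition on a two-dimensional space, since invariant forms vanish at fixed points. For $g=5$ it is two conditions on a three-dimensional space.

Put $z=\alpha/\eta$, a nonconstant anti-invariant function. The pencil is spanned by $\eta$ and $z^2\eta$. It has no base points exactly when $\deg z=g-1$.

Both quadratic strata are connected [La]. So the pencil is generically free of base points, as the following examples show.

- For $g=4$, take $w^3+a(z)w+b(z)=0$, with $a$ a general even quartic and $b$ a general odd quintic. The involution is $(z,w)\mapsto(-z,-w)$, and $\eta=dz/(3w^2+a)$.
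- For $g=5$, take the smooth plane quartic $x_0^4=Q_0Q_1$, with $Q_0,Q_1$ general conics. The quadratic differential $Q_0$ lies in $\mathcal Q(4,4)$, and $\alpha=x_0$ has simple zeros.

The projectivized quadratic stratum has dimension $g$. A pencil without base points has only finitely many divisors with a multiple point. So $\mathcal L_g$ is irreducible of dimension $g+2$.

Up to scale, a general member is $\omega=(z^2-c^2)\eta$, with zero set $Z=z^{-1}(c)\cup z^{-1}(-c)$. Its square descends to $\mathcal Q(2^3,-1^2)$ or $\mathcal Q(2^4)$. These strata have period coordinates $H^1(X,Z)^-$, of dimension $g+3$.

Let $\Gamma$ be the full preimage under $z$ of a path from $-c$ to $c$. The trace of $\omega$ to $\mathbb P^1$ vanishes, so

$$\int_\Gamma\omega=0 .$$

The boundary of $\Gamma$ is nonzero and anti-invariant. So this rational linear equation is nontrivial on the purely relative part of $H^1(X,Z)^-$. By dimension, it defines $\mathcal L_g$ locally. Hence $\mathcal L_g$ is an invariant subvariety of rank two, defined over $\mathbb Q$.

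### 8.2. Classification

Let $\mathcal M$ be primitive. Choose the point of Lemma 1 outside the proper subvariety of nontrivial translation covers of surfaces of genus at least two.

The forms $\Lambda\omega$ descend to the cover of $Y$ whose sheets are the elements of $W\ell$. That cover has genus at least $k\geq 2$, so it equals $X$. Note also that $\dim\mathcal M=\dim N+k$.

**Suppose $r=1$.** Then either $X=Y$, or $X\to Y$ is the holonomy cover of a differential in some $\mathcal Q(2^a,-1^b)$. Put $b=0$ in the first case.

Quadratic differentials on $Y$ with at most simple poles at the $b$ branch values pull back to elements $\varphi\in Q(X)$ with $\varphi/\omega$ valued in $U$. By Lemma 2, $\dim N\ge3g_Y-3+b$. By Lemma 3, $k=g$ in the first case and $k=g_Y-1+b/2$ in the second. So $\dim\mathcal M$ is at least the dimension of the locus of type 1 or 2 containing $(X,\omega)$.

**Suppose $r\ge2$.** Every vector of $U$ has coordinate sum zero, because $U$ has no invariant vectors. So it is the residue vector of a form with simple poles over $\infty$. The $U$-valued forms with at most simple poles over $\infty$ therefore form a space of dimension $r+2$. Multiplying by $\omega$ and applying Lemma 2 gives $\dim N\ge r+2$. Thus $\dim\mathcal M\ge r+4$.

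The surface $X$ is the holonomy cover of $q_0$. In the first three (A) rows of the table, the stratum of $q_0$ has dimension exactly $r+4$.

In the last two rows, choose $y_j$ in the class that occurs twice. Its reflection fixes no vector of $W\ell$. Consequently $(y-y_j)^2q_0$ lies in $\mathcal Q(4,1,-1)$ or $\mathcal Q(4,4)$, respectively, and has the same holonomy cover. So $(X,\omega)$ lies in $\mathcal L_g$, whose dimension is $g+2=r+4$.

A dense subset of $\mathcal M$ thus lies in finitely many of the listed varieties, each of dimension at most $\dim\mathcal M$. Therefore $\mathcal M$ equals one of them.

### 8.3. Primitivity

A rank two locus of type 2 has dimension $g+3$, and the whole stratum has rank $g$. So $\mathcal L_g$ is of neither type.

Suppose $\mathcal L_g$ consisted of nontrivial covers of the members of a primitive rank two locus $\mathcal M'$ in genus $g'$. The anti-invariant pencil would be pulled back. Since it has no base points, the covers would be unramified. Then $\dim\mathcal M'=g+2$, and $g'-1$ would properly divide $g-1$.

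This leaves $g'=2$ or $(g,g')=(5,3)$. In genus two the whole stratum has dimension five. In genus three, §8.2 gives $\dim\mathcal M'=6$. Both contradict $\dim\mathcal M'=g+2$. ∎
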